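\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,bm}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newcommand{\e}{\mathrm{e}}
\newcommand{\mat}[1]{\bm{#1}}
\newcommand{\eps}{\bm{\varepsilon}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pq}[1]{\left\|#1\right\|_{p\to q}}
\newcommand{\frob}[1]{\left\|#1\right\|_{\mathrm F}}
\newcommand{\C}{\mathrm{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Log}{Log}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Two-sided error bounds for random matrix approximation]
{Two-sided error bounds for random matrix approximation in every $p\to q$ norm}
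\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An unbiased entrywise sparsification scheme produces an error matrix with
independent, zero-mean entries. Gittens and Tropp bounded the expected
$\infty\to q$ norm of such a matrix. For general $p\to q$ norms, estimates of the
correct order have since been found for Gaussian entries. For arbitrary entries,
even for weighted random signs in the spectral norm, the known upper and lower
bounds differ by a factor that grows with the dimension.

This paper closes the gap. For all $p$ and $q$, it gives upper and lower bounds on
the expected $p\to q$ norm of any random matrix with independent, zero-mean
entries. They agree up to a factor that depends only on $p$ and $q$. Special cases
confirm the conjecture of Lata\l a and \'Swi\k{a}tkowski on the spectral norm of
weighted sign matrices, previously known up to a factor $\log\log\log n$, and its
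extension to $p\le 2\le q$ conjectured by Lata\l a and Strzelecka. The proof is a
chaining argument along the strong components that Bencz\'ur and Karger introduced
for graph sparsification.
\end{abstract}
\maketitle

\section{Introduction}

One way to make a computation with a large matrix $\mat{A}$ cheaper is to discard or
round its entries at random. If the entries are treated independently and without
bias, the result is a matrix $\mat{X}$ whose error $\mat{Z}=\mat{A}-\mat{X}$ has
independent, zero-mean entries. The application decides which operator norm of
$\mat{Z}$ matters. This leads to a basic question: how large is $\E\pq{\mat{Z}}$, in
terms of the magnitudes of the entries of $\mat{Z}$?

The main theorem of Gittens and Tropp \cite[Theorem 1]{GT09} treats $p=\infty$. If
$\mat{z}_k$ are the columns of $\mat{Z}$, the $\varepsilon_k$ are independent random
signs, and $q'$ is conjugate to $q$, then
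\begin{equation}\label{eqn:GT}
\E\norm{\mat{Z}}_{\infty\to q}\le 2\,\E\norm{\sum\nolimits_k\varepsilon_k\mat{z}_k}_q
+2\max_{\norm{\mat{s}}_{q'}=1}\E\sum\nolimits_k\left|\sum\nolimits_j\varepsilon_jZ_{jk}s_j\right|.
\end{equation}
This bound has two virtues: it assumes nothing more about the distributions, and it
loses no dimensional factor. Its proof uses that the dual of the domain is $\ell_1$.
For the spectral norm, \cite{GT09} relies instead on a fourth-moment inequality of
Lata\l a \cite{Lat05}, which can be off by a power of the dimension.

This paper gives an estimate that has both virtues for every pair of exponents.

\subsection{Summary of results}\label{sec:summary}

If $p=1$ or $q=\infty$, the operator norm is simply the largest norm of a column or
of a row. We therefore assume throughout that $1<p\le\infty$ and $1\le q<\infty$.
Primes denote conjugate exponents. Put
\[
\gamma=\max\{q,p'\}\quad\text{if }p\le q,\qquad\qquad
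\gamma=(1/q-1/p)^{-1}\quad\text{if }q<p .
\]
In both cases $\gamma\ge\max\{q,p'\}$.

Two quantities attached to an $m\times n$ matrix $\mat{A}$ enter the estimate. The
first is $\sigma(\mat{A})=\sigma_1(\mat{A})+\sigma_2(\mat{A})$, where
\[
\sigma_1(\mat{A})=\max_{\norm{\mat{t}}_p\le1}
\Big[\sum_j\Big(\sum_k a_{jk}^2t_k^2\Big)^{q/2}\Big]^{1/q},\qquad
\sigma_2(\mat{A})=\max_{\norm{\mat{s}}_{q'}\le1}
\Big[\sum_k\Big(\sum_j a_{jk}^2s_j^2\Big)^{p'/2}\Big]^{1/p'} .
\]
When $p\le2\le q$, these are the largest $\ell_q$ norm of a column and the largest
$\ell_{p'}$ norm of a row.

The second quantity measures the effect of a small group of signs that happen to
line up. Write $\circ$ for the entrywise product, and for $\eta\ge1$ set
\[
R_\eta(\mat{A})=\max\big\{\pq{\mat{A}\circ\mat{Y}}:\ |y_{jk}|\le1\text{ for all }j,k,\quad
\frob{\mat{Y}}^2\le\eta\big\}.
\]
A \emph{line} is a row or a column. For a set $I$ of lines, let $\mat{A}^I$ be the
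matrix $\mat{A}$ with those lines replaced by zeros. Define
\[
R(\mat{A})=\max_{N\ge1}\ \min_{|I|<N}\ R_{\log(\e N)}(\mat{A}^I).
\]
Only integers $N\le m+n$ contribute, so $R(\mat{A})\le R_{\log(\e(m+n))}(\mat{A})$.
Both $\sigma$ and $R$ depend only on the magnitudes of the entries.

The main result, Theorem \ref{thm:main}, states that every random matrix $\mat{Z}$
with independent, zero-mean entries satisfies
\begin{equation}\label{eqn:main}
\frac1{20}\,\E\big[\sigma(\mat{Z})+R(\mat{Z})\big]\ \le\ \E\pq{\mat{Z}}\ \le\
\C\,\E\big[\sqrt\gamma\,\sigma(\mat{Z})+R(\mat{Z})\big],
\end{equation}
where $\C$ is a universal constant. When $q<p$, the term $R(\mat{Z})$ can be omitted.
When $p\le q$, it cannot.

For weighted signs $Z_{jk}=a_{jk}\varepsilon_{jk}$ the outer expressions in
\eqref{eqn:main} are deterministic. In particular, with universal constants,
\[
\E\norm{(a_{jk}\varepsilon_{jk})}_{2\to2}\asymp
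\max_j\Big(\sum\nolimits_k a_{jk}^2\Big)^{1/2}
+\max_k\Big(\sum\nolimits_j a_{jk}^2\Big)^{1/2}+R(\mat{A}).
\]
This is the conjecture of Lata\l a and \'Swi\k{a}tkowski \cite{LSw22}. The
corresponding statement for $p\le2\le q$ was conjectured by Lata\l a and Strzelecka
\cite{LSt25}. Corollary \ref{cor:conj} gives both in their original form.

The new part of \eqref{eqn:main} is the range $p\le q$. For $q<p$, the estimate
with some constant depending on $p$ and $q$ already follows from recent work of
Pellegrino and Teixeira \cite{PT26}. We include that range because the same argument
covers it and gives the constant $\C\sqrt\gamma$.

\subsection{Outline}
Section \ref{sec:related} reviews earlier work, and Section \ref{sec:background}
collects notation and tools. Section \ref{sec:subg} contains the chaining argument,
which applies to any subgaussian matrix. Section \ref{sec:indep} proves
\eqref{eqn:main}, adds a tail bound, and shows that each term is needed. Section
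\ref{sec:spectral} specializes to the spectral norm and its neighbors and compares
the results with earlier ones.

\section{Related Work}\label{sec:related}

\subsection{Randomized sparsification}
Achlioptas and McSherry \cite{AM07} and Arora, Hazan, and Kale \cite{AHK06} analyze
particular entrywise schemes in the spectral norm. Gittens and Tropp \cite{GT09}
consider all unbiased schemes with independent entries at once. They prove
\eqref{eqn:GT} by symmetrization and the Rademacher comparison theorem, and they
derive explicit $\infty\to1$ and $\infty\to2$ bounds from it.

\subsection{Gaussian matrices}
For independent Gaussian entries with arbitrary variances, the order of the expected
norm is now known for all exponents. Lata\l a, van Handel, and Youssef \cite{LvHY18}
settled the spectral case, building on Bandeira and van Handel \cite{BvH16}. Lata\l a
and Strzelecka \cite{LSt25} settled the range $p\le2\le q$. Bednorz, Martynek, and
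Meller \cite{BMM26} have proposed a proof of the sharp dependence on the exponents in
that range, which is finer than our factor $\sqrt\gamma$. Adamczak, Prochno,
Strzelecka, and Strzelecki \cite{APSS24} introduced the quantities $\sigma_1$ and
$\sigma_2$, proved bounds with logarithmic losses for all exponents, and conjectured
the Gaussian answer. Pellegrino and Teixeira \cite{PT26} proved the remaining cases
of that conjecture.

Gaussian results give upper bounds for other distributions by symmetrization. When
$p\le q$, these can have the wrong order. A diagonal sign matrix has norm one, while
its Gaussian counterpart has norm about $\sqrt{\log n}$.

\subsection{Sign matrices and general entries}
Seginer \cite{Seg00} showed that the expected spectral norm of a weighted $n\times n$
sign matrix is at most $\C(\log n)^{1/4}\sigma(\mat{A})$, and that this factor can
occur. Lata\l a and \'Swi\k{a}tkowski \cite{LSw22} identified the missing term, of
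which $R$ is a deterministic version. They proved the lower bound for $p=q=2$ and
conjectured the upper bound. The closest earlier result is that of Lata\l a
\cite{Lat24}, who proved the conjecture for weights in $\{0,1\}$, and up to a factor
$\log\log\log n$ for general weights. Meller \cite{Mel25} obtained spectral estimates
up to a power of $\log\log n$ for symmetric entries with regularly growing moments.
For other exponents $p\le q$, the bounds we know of are those in \cite{APSS24} and
those inherited from the Gaussian case.

\subsection{Random sampling of graphs}
Several ingredients of our proof come from graph algorithms. Strong components, and
Proposition \ref{prop:strong} about them, are due to Bencz\'ur and Karger \cite{BK15}.
The ordering in Proposition \ref{prop:order} is the maximum adjacency ordering of
Nagamochi and Ibaraki \cite{NI92}. The growth process in Lemma \ref{lem:count} is a
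random threshold model of the kind studied by Kempe, Kleinberg, and Tardos
\cite{KKT03}; we use it to obtain a Kraft-type inequality. Rounding test vectors to
powers of two and taking a union bound over connected supports goes back at least to
Bilu and Linial \cite{BL06}, and connected supports are also central in \cite{Lat24}.
A direct count of connected sets costs the logarithm of the maximum degree for each
vertex. Replacing connectivity with strong connectivity is what removes this cost.

\section{Background}\label{sec:background}

All matrices are real. We write $\langle\mat{B},\mat{Y}\rangle=\sum_{jk}b_{jk}y_{jk}$
and $\norm{S}_{L_\eta}=(\E|S|^\eta)^{1/\eta}$. Logarithms are natural, and
$\log_+x=\max\{0,\log x\}$. The letter $\C$ denotes a universal constant that may
change between occurrences. For a vector $\mat{u}$ and an index set $U$, the vector
$\mat{u}_U$ agrees with $\mat{u}$ on $U$ and vanishes elsewhere. The matrix $\eps$ has
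independent entries uniform on $\{\pm1\}$ and is independent of everything else.

We use three standard facts about random signs.

\begin{prop}\label{prop:signs}
\begin{enumerate}
\item[(a)] \cite[Lemma 6.3]{LT91} If $\mat{Z}$ has independent, zero-mean entries,
then $\frac12\E\norm{\mat{Z}\circ\eps}\le\E\norm{\mat{Z}}\le2\,\E\norm{\mat{Z}\circ\eps}$
for every norm.
\item[(b)] \cite{LO94} For every fixed $\mat{A}$ and every seminorm,
$(\E\norm{\mat{A}\circ\eps}^2)^{1/2}\le\sqrt2\,\E\norm{\mat{A}\circ\eps}$.
\item[(c)] \cite{Bon70} If $S=\langle\mat{B},\eps\rangle$ and $1<a\le b<\infty$, then
$\norm{S}_{L_b}\le\sqrt{(b-1)/(a-1)}\,\norm{S}_{L_a}$.
\end{enumerate}
\end{prop}

Parts (b) and (c) imply, for $S=\langle\mat{B},\eps\rangle$ and every $\eta\ge1$, that
\begin{equation}\label{eqn:khin}
\E|S|\ge\frob{\mat{B}}/\sqrt2,\qquad
\norm{S}_{L_\eta}\le\sqrt\eta\,\frob{\mat{B}},\qquad
\norm{S}_{L_{4\eta}}\le4\norm{S}_{L_\eta}.
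\end{equation}
We also need the usual weighted union bound.

\begin{prop}\label{prop:max}
Let $\{S_i\}$ be a countable family with $\Prob{|S_i|>x}\le2\e^{-x^2/2}$ for $x>0$.
If $L_i\ge1$ and $\sum_i\e^{-L_i}\le1$, then $\E\sup_i|S_i|/\sqrt{L_i}\le3$.
\end{prop}

\begin{proof}
For $x\ge2$ we have $x^2L_i/2\ge L_i+x^2/4$. The supremum therefore exceeds $x$ with
probability at most $2\e^{-x^2/4}$, and $2+\int_2^\infty2\e^{-x^2/4}\,dx\le3$.
\end{proof}

Now consider a finite graph with nonnegative edge weights, and let $\kappa>0$. A
nonempty vertex set $U$ is \emph{$\kappa$-connected} if, whenever $U$ is split into
two nonempty parts, the edges between the parts have total weight at least $\kappa$.
Single vertices are $\kappa$-connected. So is the union of two intersecting
$\kappa$-connected sets, because any split of the union splits one of them. The
maximal $\kappa$-connected sets therefore partition the vertices. They are the
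\emph{$\kappa$-strong components}. A component is \emph{nontrivial} if it has at least
two vertices.

Increasing $\kappa$ refines the partition. If $U$ is a union of $\kappa$-strong
components and $\kappa'\ge\kappa$, the $\kappa'$-strong components inside $U$ are
exactly those of the graph induced on $U$.

\begin{prop}[\cite{BK15}]\label{prop:strong}
In a graph with $N$ vertices, the edges that join different $\kappa$-strong
components have total weight at most $\kappa(N-1)$.
\end{prop}

\begin{proof}
Start with the whole vertex set. As long as some part is not $\kappa$-connected, split
it along a cut of weight less than $\kappa$. No $\kappa$-connected set is ever
divided, so the final parts are the strong components. There are at most $N-1$ splits.
\end{proof}

\begin{prop}\label{prop:order}
Let $U$ be $1$-connected and let $o\in U$. Then $U$ has an ordering that begins with
$o$ and satisfies
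\[
\sum\nolimits_{v\in U\setminus\{o\}}\log_+(1/d_v)\le2|U|,
\]
where $d_v$ is the total weight of the edges between $v$ and its predecessors.
\end{prop}

\begin{proof}
At each step, append a vertex whose total weight to the vertices already listed is
largest. Fix $\delta>0$, and suppose that exactly $b\ge1$ vertices $v\ne o$ have
$d_v\le\delta$. Cut the list just before each of them, producing $b+1$ intervals.

A vertex in any interval after the first was a candidate when that interval was begun.
Its weight to all earlier intervals is therefore at most $\delta$. So the edges
between different intervals weigh at most $\delta|U|$ in total. They weigh at least
$(b+1)/2$, since weight at least one leaves each interval. Hence $b\le2\delta|U|$, and
\[
\sum\nolimits_{v\ne o}\log_+(1/d_v)=\int_0^\infty\#\{v\ne o:d_v<\e^{-x}\}\,dx\le2|U|.
\qedhere
\]
\end{proof}

\section{The $p\to q$ norm of a Subgaussian Matrix}\label{sec:subg}

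In this section $\mat{A}$ is a fixed $m\times n$ matrix and
$\mat{M}=\mat{A}\circ\mat{\xi}$, where the random matrix $\mat{\xi}$ satisfies
\begin{equation}\label{eqn:subg}
\E\exp\langle\mat{B},\mat{\xi}\rangle\le\exp\big(\frob{\mat{B}}^2/2\big)
\qquad\text{for every }\mat{B}.
\end{equation}
The sign matrix $\eps$ is an example. We discard the trivial case $\mat{A}=\mat{0}$
and normalize $\sigma(\mat{A})=1$.

It is convenient to treat rows and columns alike. Let $V$ be the set of all $m+n$
lines, and identify $\mat{u}\in\R^V$ with a pair
$(\mat{s},\mat{t})\in\R^m\times\R^n$. Put $a_{vw}=a_{wv}=a_{jk}$ if $v$ is row $j$ and
$w$ is column $k$, and $a_{vw}=0$ if $v$ and $w$ are of the same kind. Let $r_v=q$ for
a row and $r_v=p'$ for a column, so that $1\le r_v\le\gamma$. Define
\[
Q(\mat{u})=\mat{s}^T\mat{M}\mat{t},\qquad
h_v(\mat{u})=\Big(\sum\nolimits_w a_{vw}^2u_w^2\Big)^{1/2},\qquad
\mathcal{B}=\{(\mat{s},\mat{t}):\norm{\mat{s}}_{q'}\le1,\ \norm{\mat{t}}_p\le1\}.
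\]
The normalization gives $|a_{vw}|\le1$. By the definition of $\sigma$ and H\"older's
inequality, every $\mat{u}\in\mathcal{B}$ satisfies
\begin{equation}\label{eqn:basic}
\sum\nolimits_v h_v(\mat{u})^{r_v}\le\sigma_1^q+\sigma_2^{p'}\le1,\qquad
\sum\nolimits_v|u_v|\,h_v(\mat{u})\le\sigma_1+\sigma_2=1 .
\end{equation}
Let $G(\mat{u})$ be the graph on $V$ with edge weights $(a_{vw}u_vu_w)^2$. The edges at
$v$ have total weight $u_v^2h_v(\mat{u})^2$. We write $cG(\mat{u})$ for the same graph
with all weights multiplied by $c$.

Call a vector \emph{dyadic} if each nonzero coordinate has the form $\pm2^i$ with
$i\in\mathbb{Z}$. Then
\begin{equation}\label{eqn:dyadic}
\pq{\mat{M}}\le4\sup\{|Q(\mat{u})|:\mat{u}\in\mathcal{B}\text{ dyadic}\}.
\end{equation}
Indeed, given $\mat{u}\in\mathcal{B}$, round each nonzero $|u_v|$ down to a power of
two $\bar u_v$, and put $\bar u_v=0$ otherwise. The box
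$\prod_v[-2\bar u_v,2\bar u_v]$ contains $\mat{u}$, and $|Q|$ attains its maximum over
this box at a corner.

The plan is to expand $Q(\mat{u})$ along the strong components of $G(\mat{u})$ at all
scales. Proposition \ref{prop:strong} controls the size of each increment. Proposition
\ref{prop:order} controls how many increments are possible.

\subsection{Patterns and their cost}

Let $\lambda>0$. A nonzero dyadic vector $\mat{z}\in\R^V$ is a
\emph{$\lambda$-pattern} if its support is the union of the nontrivial $1$-strong
components of $\lambda^2G(\mat{z})$. These components are its \emph{blocks}. A pattern
with only one block is a \emph{$\lambda$-cluster}. Patterns need not lie in
$\mathcal{B}$. The \emph{cost} of a pattern is
\begin{equation}\label{eqn:cost}
H_\lambda(\mat{z})=\sum_{v\in\supp\mat{z}}
\Big[5\gamma\big(1+\log_+|z_v|\big)+\log_+\frac1{|z_v|}\Big]
+\sum_{v\in V}\min\big\{1,(\lambda h_v(\mat{z}))^{2r_v}\big\}.
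\end{equation}
The next lemma says that this cost suffices to describe the pattern, once one vertex
of each block is known. No dimension appears in it.

\begin{lemma}\label{lem:count}
Fix $\lambda>0$ and $O\subset V$. Then $\sum_{\mat{z}}\e^{-H_\lambda(\mat{z})}\le1$,
where the sum is over the $\lambda$-patterns for which $O$ consists of exactly one
vertex from each block.
\end{lemma}

\begin{proof}
We construct a random vector that equals each such $\mat{z}$ with probability at least
$\e^{-H_\lambda(\mat{z})}$. Take independent random values $\zeta_v$ and thresholds
$\tau_v$, for $v\in V$, with
\[
\Prob{\zeta_v=2^i}=\Prob{\zeta_v=-2^i}=\tfrac16\,2^{-|i|}\quad(i\in\mathbb{Z}),\qquad
\Prob{\tau_v\le x}=\tfrac12\min\{1,x^{2r_v}\}\quad(0\le x<\infty).
\]
Thus $\tau_v=\infty$ with probability one half. Set $S_0=O$ and
\[
S_{i+1}=S_i\cup\{v:\tau_v\le\lambda h_v(\mat{\zeta}_{S_i})\}.
\]
These sets stabilize at a set $S$. The random vector is $\mat{\zeta}_S$.

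Fix a pattern $\mat{z}$ as in the statement, with support $U$. Order each block by
Proposition \ref{prop:order}, applied in $\lambda^2G(\mat{z})$, starting from its
vertex in $O$. If $P_v$ is the set of predecessors of $v$ in its block, then
\[
d_v=\lambda^2z_v^2\,h_v(\mat{z}_{P_v})^2,\qquad
\sum\nolimits_{v\in U\setminus O}\log_+(1/d_v)\le2|U|.
\]
Consider the event $\Omega$ on which
\[
\zeta_v=z_v\quad(v\in U),\qquad
\tau_v\le\sqrt{d_v}/|z_v|\quad(v\in U\setminus O),\qquad
\tau_v>\lambda h_v(\mat{z})\quad(v\notin U).
\]
On $\Omega$, if $S_i\subset U$ then $h_v(\mat{\zeta}_{S_i})\le h_v(\mat{z})$, so no
vertex outside $U$ is ever added. A vertex $v\in U\setminus O$ is added at the latest
when all of $P_v$ is present. Hence $S=U$ and $\mat{\zeta}_S=\mat{z}$.

Use independence, the bound $r_v\le\gamma$, and the inequality $-\log(1-x/2)\le x$ on
$[0,1]$ to get
\begin{align*}
-\log\Prob{\Omega}\le{}&\sum_{v\in U}\Big[\log6+\log_+|z_v|+\log_+\frac1{|z_v|}\Big]
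+\sum_{v\in U\setminus O}\Big[\log2+2\gamma\log_+|z_v|+\gamma\log_+\frac1{d_v}\Big]\\
&+\sum_{v\notin U}\min\big\{1,(\lambda h_v(\mat{z}))^{2r_v}\big\}.
\end{align*}
Since $\log12+2\gamma\le5\gamma$, this is at most $H_\lambda(\mat{z})$.
\end{proof}

We record two more properties of a $\lambda$-pattern $\mat{z}$. First, any vertex $v$
of a block $U$ has weight at least one to the rest of $U$. Some $w\in U$ therefore has
$\lambda|a_{vw}z_vz_w|\ge|U|^{-1/2}\ge\e^{-|U|}$. So each block $U$ contains $v,w$ with
\begin{equation}\label{eqn:bigentry}
\lambda|a_{vw}|\ge\exp\Big(-\sum\nolimits_{x\in U}\big(1+\log_+|z_x|\big)\Big).
\end{equation}

Second, write $\mat{z}=(\mat{s},\mat{t})$ and define the \emph{increment}
\[
\Delta_\lambda(\mat{z})=\lambda\sum a_{jk}\xi_{jk}s_jt_k .
\]
The sum runs over the pairs for which row $j$ and column $k$ lie in the same block but
in different $4$-strong components of $\lambda^2G(\mat{z})$. By Proposition
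\ref{prop:strong}, the squares of the coefficients of the $\xi_{jk}$ add up to at most
$4|\supp\mat{z}|$. Thus \eqref{eqn:subg} gives
\begin{equation}\label{eqn:inctail}
\Prob{|\Delta_\lambda(\mat{z})|>2x\sqrt{|\supp\mat{z}|}}\le2\e^{-x^2/2}\qquad(x>0).
\end{equation}

\subsection{Decomposition of a test vector}

Let $\Theta=\{1,\frac12,\frac14,\dots\}$. All sums over $\theta$ run over $\Theta$. For
$\theta\in\Theta$, let $\alpha_\theta$ and $\beta_\theta$ be the largest powers of two
that do not exceed $\theta^{1/q'}$ and $\theta^{1/p}$, respectively. Put
\[
T_\theta(\mat{s},\mat{t})=(\mat{s}/\alpha_\theta,\ \mat{t}/\beta_\theta),\qquad
\lambda_\theta=\alpha_\theta\beta_\theta/\theta .
\]
Then $\lambda_\theta$ is a power of two, and
\begin{equation}\label{eqn:scaling}
\lambda_\theta\le\theta^{1/p-1/q},\qquad
\lambda_\theta^2\,G(T_\theta\mat{u})=\theta^{-2}G(\mat{u}).
\end{equation}

Fix a dyadic $\mat{u}\in\mathcal{B}$. Let $\mathcal{P}_\theta$ be the family of
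nontrivial $\theta^2$-strong components of $G(\mat{u})$, and let $U_\theta$ be their
union. Each $v\in U_\theta$ satisfies $|u_v|h_v(\mat{u})\ge\theta$. In particular, the
family $\mathcal{P}_2$, defined in the same way, is empty by \eqref{eqn:basic}.

By \eqref{eqn:scaling}, the vector $T_\theta\mat{u}_U$ is a $\lambda_\theta$-cluster for
each $U\in\mathcal{P}_\theta$. If $U_\theta\ne\emptyset$, then
$T_\theta\mat{u}_{U_\theta}$ is a $\lambda_\theta$-pattern whose blocks are the members
of $\mathcal{P}_\theta$. For $U\in\mathcal{P}_\theta$ or $U=U_\theta$, abbreviate
\[
H(\theta,U)=H_{\lambda_\theta}(T_\theta\mat{u}_U),\qquad
\Delta(\theta,U)=\Delta_{\lambda_\theta}(T_\theta\mat{u}_U),
\]
with both equal to zero if $U$ is empty. The definition of the increment gives
\begin{equation}\label{eqn:step}
Q(\mat{u}_U)=\theta\,\Delta(\theta,U)
+\sum_{U'\in\mathcal{P}_{2\theta},\ U'\subset U}Q(\mat{u}_{U'})
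\qquad(U\in\mathcal{P}_\theta).
\end{equation}
Choose $\theta_0\in\Theta$ so that $\theta_0^2$ is below every positive weight of
$G(\mat{u})$. Each edge of positive weight then lies inside a member of
$\mathcal{P}_{\theta_0}$, so
\begin{equation}\label{eqn:start}
Q(\mat{u})=\sum\nolimits_{U\in\mathcal{P}_{\theta_0}}Q(\mat{u}_U).
\end{equation}
The next lemma shows that sizes and costs can be summed over all scales without loss.

\begin{lemma}\label{lem:budget}
Every dyadic $\mat{u}\in\mathcal{B}$ satisfies
\[
\sum\nolimits_\theta\theta\,|U_\theta|\le2
\qquad\text{and}\qquad
\sum\nolimits_\theta\theta\,H(\theta,U_\theta)\le68\gamma .
\]
If $p\le q$, then also
$\sum_\theta\theta\sum_{U\in\mathcal{P}_\theta}H(\theta,U)\le68\gamma$.
\end{lemma}

\begin{proof}
For $x\ge0$, geometric summation and the inequality $\log y\le\sqrt y$ give
\begin{equation}\label{eqn:geom}
\sum\nolimits_{\theta\le x}\theta\le2x,\qquad
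\sum\nolimits_\theta\theta\log_+(x/\theta)\le4x .
\end{equation}
The first claim follows from \eqref{eqn:basic} and \eqref{eqn:geom}, because
$v\in U_\theta$ implies $\theta\le|u_v|h_v(\mat{u})$.

Let $\mat{z}=T_\theta\mat{u}_U$, where $U\in\mathcal{P}_\theta$ or $U=U_\theta$. The
choice of $\alpha_\theta$ and $\beta_\theta$ ensures that, for every $v\in V$,
\begin{equation}\label{eqn:rescaled}
|z_v|\le2|u_v|\,\theta^{-1/r_v'},\qquad
(\lambda_\theta h_v(\mat{z}))^{r_v}\le h_v(\mat{u}_U)^{r_v}/\theta .
\end{equation}
In either of the two remaining claims, write the left side as $F+S$, where $F$ comes
from the first sum in \eqref{eqn:cost} and $S$ from the second.

We begin with $F$, which is the same in both claims. Put $x_v=|u_v|^{r_v'}$ if
$r_v'<\infty$ and $x_v=0$ otherwise, so that $\sum_vx_v\le2$. For $v\in U$ we have
$\lambda_\theta|z_v|h_v(\mat{z})\ge1$. Hence \eqref{eqn:rescaled} yields
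\[
\log_+|z_v|\le1+\log_+(x_v/\theta),\qquad
\log_+(1/|z_v|)\le\log_+\big(h_v(\mat{u})^{r_v}/\theta\big).
\]
By the first claim, \eqref{eqn:basic}, and \eqref{eqn:geom},
\[
F\le5\gamma\Big(2\sum\nolimits_\theta\theta|U_\theta|+4\sum\nolimits_vx_v\Big)
+4\sum\nolimits_vh_v(\mat{u})^{r_v}\le60\gamma+4 .
\]

It remains to show that $S\le4$. Let $\psi(x)=\min\{x,1/x\}$, with $\psi(0)=0$. Then
$\theta\min\{1,(g/\theta)^2\}=g\,\psi(g/\theta)$ for $g\ge0$. Moreover,
$\sum_i\psi(y_i)\le4$ for any nonnegative sequence with $y_{i+1}\ge2y_i$. Write
$g_v(U)=h_v(\mat{u}_U)^{r_v}$, which increases with $U$. In the second claim,
\[
S\le\sum\nolimits_vg_v(V)\sum\nolimits_\theta\psi\big(g_v(V)/\theta\big)
\le4\sum\nolimits_vg_v(V)\le4 .
\]

For the third claim, we dominate $g_v$ by a measure. Define
\[
\mu_{vw}=\begin{cases}
a_{vw}^2u_w^2\,h_v(\mat{u})^{r_v-2},&r_v>2,\\
|a_{vw}u_w|^{r_v},&r_v\le2 .
\end{cases}
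\]
In both cases $g_v(U)\le\sum_{w\in U}\mu_{vw}$. The sum of $\mu_{vw}$ over all rows $v$
and all $w$ is at most $\sigma_1^q$. For $q>2$ this is the definition of $\sigma_1$.
For $q\le2$, write $\mat{u}=(\mat{s},\mat{t})$; the sum is
$\sum_k|t_k|^q\sum_j|a_{jk}|^q\le\sigma_1^q\norm{\mat{t}}_q^q$, and
$\norm{\mat{t}}_q\le1$ because $p\le q$. In the same way, since $q'\le p'$, the columns
$v$ contribute at most $\sigma_2^{p'}$. So $\sum_{v,w}\mu_{vw}\le1$.

Let $U_\theta(w)$ be the $\theta^2$-strong component of $G(\mat{u})$ containing $w$.
Then
\[
S\le\sum_v\sum_\theta\sum_{U\in\mathcal{P}_\theta}g_v(U)\,\psi\Big(\frac{g_v(U)}\theta\Big)
\le\sum_{v,w}\mu_{vw}\sum_\theta\psi\Big(\frac{g_v(U_\theta(w))}\theta\Big).
\]
When $\theta$ is halved, $U_\theta(w)$ can only grow, so the argument of $\psi$ at least
doubles. The inner sum is at most $4$, and $S\le4$.
\end{proof}

\subsection{Expected $p\to q$ norm}

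Lemma \ref{lem:count} leaves one vertex in each block unaccounted for. When $p\le q$,
the price of locating it is the weak moment
\[
W(\mat{M})=\max_{N\ge1}\ \min_{|I|<N}\ \max_{(\mat{s},\mat{t})\in\mathcal{B}}
\norm{\mat{s}^T\mat{M}^I\mat{t}}_{L_{\log(\e N)}} .
\]

\begin{thm}\label{thm:subg}
Let $\mat{A}$ be a fixed matrix, let $\mat{\xi}$ satisfy \eqref{eqn:subg}, and put
$\mat{M}=\mat{A}\circ\mat{\xi}$. Then
\[
\E\pq{\mat{M}}\le\begin{cases}
\C\big[\sqrt\gamma\,\sigma(\mat{A})+W(\mat{M})\big],&p\le q,\\
\C\sqrt\gamma\,\sigma(\mat{A}),&q<p .
\end{cases}
\]
\end{thm}

\begin{proof}[Proof for $p\le q$]
By homogeneity, we may keep the normalization $\sigma(\mat{A})=1$. Write
$W=W(\mat{M})$. Consider all pairs $(\lambda,\mat{z})$ in which $\lambda\in\Theta$ and
$\mat{z}$ is a $\lambda$-cluster. By \eqref{eqn:scaling} we have
$\lambda_\theta\in\Theta$, so these pairs include every
$(\lambda_\theta,T_\theta\mat{u}_U)$ with $U\in\mathcal{P}_\theta$.

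Since $|a_{vw}|\le1$, inequality \eqref{eqn:bigentry} gives
$\e^{-H_\lambda(\mat{z})}\le\lambda$. For each $o\in V$, Lemma \ref{lem:count} with
$O=\{o\}$ then shows that
\[
\sum_{(\lambda,\mat{z}):\ o\in\supp\mat{z}}\e^{-2H_\lambda(\mat{z})}
\le\sum_{\lambda\in\Theta}\lambda=2 .
\]
For $i\ge0$, let $I_i$ attain the minimum in the definition of $W$ for $N=2^i$. Then
$I_0=\emptyset$, and we take $I_i=V$ once $2^i>m+n$. The \emph{rank} of a pair
$(\lambda,\mat{z})$ is the least $i\ge1$ for which $\supp\mat{z}$ meets $I_i$. As
$|I_i|<2^i$,
\begin{equation}\label{eqn:rank}
\sum_{(\lambda,\mat{z})\text{ of rank }i}\e^{-2H_\lambda(\mat{z})}\le2^{i+1}.
\end{equation}
Call a pair of rank $i$ \emph{cheap} if $H_\lambda(\mat{z})\le i$, and \emph{costly}
otherwise.

\emph{Cheap pairs.} For a cluster $\mat{z}=(\mat{s},\mat{t})$, both $\mat{s}$ and
$\mat{t}$ are nonzero. Put
$Y(\mat{z})=|Q(\mat{z})|/(\norm{\mat{s}}_{q'}\norm{\mat{t}}_p)$, and let $\Gamma_0$ be
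the supremum of $Y(\mat{z})$ over the cheap pairs. (An empty supremum is zero.) By
\eqref{eqn:rank}, there are at most $2^{i+1}\e^{2i}\le\e^{4i}$ cheap pairs of rank $i$.
Their supports miss $I_{i-1}$, so $\norm{Y(\mat{z})}_{L_\eta}\le W$ for
$\eta=\log(\e2^{i-1})\ge\max\{1,i/2\}$. With $K=\e^{10}$, it follows that
\[
\E\big[Y(\mat{z})\,\mathbf{1}_{Y(\mat{z})>KW}\big]\le K^{1-\eta}W\le KW\e^{-5i}.
\]
Therefore
\[
\E\Gamma_0\le KW+\sum\nolimits_{i\ge1}\e^{4i}\,KW\e^{-5i}\le2KW .
\]

\emph{Costly pairs.} By \eqref{eqn:rank}, the sum of $\e^{-4H_\lambda(\mat{z})}$ over the
costly pairs is at most $\sum_{i\ge1}2^{i+1}\e^{-2i}\le1$. Proposition \ref{prop:max}
and \eqref{eqn:inctail} give $\E\Gamma_1\le12$, where
\[
\Gamma_1=\sup_{(\lambda,\mat{z})\text{ costly}}
\frac{|\Delta_\lambda(\mat{z})|}{\sqrt{|\supp\mat{z}|\,H_\lambda(\mat{z})}} .
\]

\emph{Chaining.} Fix a dyadic $\mat{u}=(\mat{s},\mat{t})\in\mathcal{B}$ and start from
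\eqref{eqn:start}. Given a term $Q(\mat{u}_U)$ at scale $\theta$, keep it if
$(\lambda_\theta,T_\theta\mat{u}_U)$ is cheap. Otherwise expand it by \eqref{eqn:step},
and treat the new terms at scale $2\theta$ in the same way. The procedure ends because
$\mathcal{P}_2$ is empty.

The sets $U$ in the kept terms are pairwise disjoint. By H\"older's inequality and
$p\le q$, these terms have total magnitude at most
\[
\Gamma_0\sum_U\norm{\mat{s}_U}_{q'}\norm{\mat{t}_U}_p
\le\Gamma_0\Big(\sum_U\norm{\mat{s}_U}_{q'}^{q'}\Big)^{1/q'}
\Big(\sum_U\norm{\mat{t}_U}_p^q\Big)^{1/q}\le\Gamma_0 .
\]
Every increment comes from a costly pair, and each $(\theta,U)$ occurs at most once. By
Cauchy--Schwarz and Lemma \ref{lem:budget}, the increments have total magnitude at most
\[
\Gamma_1\sum_\theta\sum_{U\in\mathcal{P}_\theta}\theta\sqrt{|U|\,H(\theta,U)}
\le\Gamma_1\sqrt{2\cdot68\gamma}\le12\sqrt\gamma\,\Gamma_1 .
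\]
Thus $|Q(\mat{u})|\le\Gamma_0+12\sqrt\gamma\,\Gamma_1$. The right side does not depend
on $\mat{u}$. Apply \eqref{eqn:dyadic} and take expectations.
\end{proof}

\begin{proof}[Proof for $q<p$]
Again $\sigma(\mat{A})=1$. In this range few lines carry large entries, and we use them
to locate the blocks. Repeatedly select an entry of largest magnitude among those whose
row and column are both unused, until no such entry remains. Put $\nu_v=|a_{jk}|^\gamma$
for the two lines $v$ of each selected entry $a_{jk}$, and $\nu_v=0$ for unused lines.

The selected entries lie in distinct rows and columns, and $1/q=1/\gamma+1/p$. By the
equality case of H\"older's inequality, their $\ell_\gamma$ norm is at most
$\sigma_1\le1$. Also, each entry was a candidate at the step when one of its lines was
first used. Hence
\[
\sum\nolimits_v\nu_v\le2,\qquad |a_{vw}|^\gamma\le\max\{\nu_v,\nu_w\}.
\]

Let $\mat{z}$ be a $\lambda_\theta$-pattern. We have $\lambda_\theta^\gamma\le1/\theta$ by
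\eqref{eqn:scaling}. So \eqref{eqn:bigentry} provides, in each block $U$, a vertex $o$
with
\[
\log_+(\theta/\nu_o)\le\gamma\sum\nolimits_{v\in U}\big(1+\log_+|z_v|\big).
\]
Choose one such vertex in each block to form a set $O_\theta(\mat{z})$. Let $\pi_\theta$
be the law of a random subset of $V$ that contains each $v$ independently with
probability $\frac12\min\{1,(\nu_v/\theta)^2\}$. Put
$b_\theta=\sum_v\min\{1,(\nu_v/\theta)^2\}$. Then
\[
-\log\pi_\theta(O_\theta(\mat{z}))\le
\sum_{o\in O_\theta(\mat{z})}\big[\log2+2\log_+(\theta/\nu_o)\big]+b_\theta
\le H_{\lambda_\theta}(\mat{z})+b_\theta .
\]
Group the patterns according to $O_\theta(\mat{z})$ and apply Lemma \ref{lem:count}:
\[
\sum\nolimits_{\mat{z}}\e^{-2H_{\lambda_\theta}(\mat{z})-b_\theta}
\le\sum\nolimits_O\pi_\theta(O)=1 .
\]
The numbers $L(\theta,\mat{z})=2H_{\lambda_\theta}(\mat{z})+b_\theta+\log(2/\theta)$
therefore satisfy $\sum_{\theta,\mat{z}}\e^{-L(\theta,\mat{z})}\le1$. Proposition
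\ref{prop:max} and \eqref{eqn:inctail} give $\E\Gamma\le6$, where
\[
\Gamma=\sup_{\theta,\mat{z}}
\frac{|\Delta_{\lambda_\theta}(\mat{z})|}{\sqrt{|\supp\mat{z}|\,L(\theta,\mat{z})}} .
\]

For a dyadic $\mat{u}\in\mathcal{B}$, expanding \eqref{eqn:start} completely by
\eqref{eqn:step} gives $Q(\mat{u})=\sum_{\theta\ge\theta_0}\theta\Delta(\theta,U_\theta)$.
The estimate for $\psi$ in the proof of Lemma \ref{lem:budget} shows that
$\sum_\theta\theta b_\theta\le4\sum_v\nu_v\le8$. Moreover,
$\sum_\theta\theta\log(2/\theta)\le3$. By Cauchy--Schwarz and Lemma \ref{lem:budget},
\[
|Q(\mat{u})|\le\Gamma\sqrt{2(136\gamma+11)}\le18\sqrt\gamma\,\Gamma .
\]
Apply \eqref{eqn:dyadic} and take expectations.
\end{proof}

\section{Approximation in the $p\to q$ norm}\label{sec:indep}

We now prove the matching lower bound and pass from signs to arbitrary independent
entries. The notation $V$, $h_v$, $\mathcal{B}$ is as before, but $\sigma(\mat{A})$ is
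no longer normalized.

\subsection{Expected error}

Call $\mat{Y}$ \emph{$\eta$-admissible} if $|y_{jk}|\le1$ for all $j,k$ and
$\frob{\mat{Y}}^2\le\eta$. The next lemma shows that $R_\eta$ is attained on a small
submatrix, up to an error $\sigma$.

\begin{lemma}\label{lem:local}
For every $I\subset V$ and $\eta\ge1$, there are a set $U\subset V\setminus I$ with
$|U|\le\eta$ and an $\eta$-admissible $\mat{Y}$, supported on entries with both lines in
$U$, such that $\pq{\mat{A}\circ\mat{Y}}\ge R_\eta(\mat{A}^I)-\sigma(\mat{A})$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(\mat{A})$. Choose an $\eta$-admissible $\mat{Y}$ and a vector
$\mat{u}=(\mat{s},\mat{t})\in\mathcal{B}$ vanishing on $I$ such that
$\mat{s}^T(\mat{A}\circ\mat{Y})\mat{t}=R_\eta(\mat{A}^I)$. Let
$U=\{v:|u_v|h_v(\mat{u})>\sigma/\eta\}$. Since $\sum_v|u_v|h_v(\mat{u})\le\sigma$, we have
$|U|\le\eta$. The sum of $(a_{jk}s_jt_k)^2$ over entries with a line outside $U$ is at
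most
\[
\sum\nolimits_{v\notin U}u_v^2h_v(\mat{u})^2\le\sigma^2/\eta .
\]
By Cauchy--Schwarz, setting these entries of $\mat{Y}$ to zero changes
$\mat{s}^T(\mat{A}\circ\mat{Y})\mat{t}$ by at most $\sigma$.
\end{proof}

\begin{thm}\label{thm:main}
Let $1<p\le\infty$ and $1\le q<\infty$. Every random matrix $\mat{Z}$ with independent,
zero-mean entries satisfies
\[
\frac1{20}\,\E\big[\sigma(\mat{Z})+R(\mat{Z})\big]\le\E\pq{\mat{Z}}
\le\C\,\E\big[\sqrt\gamma\,\sigma(\mat{Z})+R(\mat{Z})\big].
\]
Every fixed matrix $\mat{A}$ satisfies
\begin{equation}\label{eqn:rad}
\frac1{10}\big[\sigma(\mat{A})+R(\mat{A})\big]\le\E\pq{\mat{A}\circ\eps}
\le\C\big[\sqrt\gamma\,\sigma(\mat{A})+R(\mat{A})\big].
\end{equation}
If $q<p$, both upper bounds hold without the term $R$.
\end{thm}

\begin{proof}
The first statement follows from Proposition \ref{prop:signs}(a) by applying
\eqref{eqn:rad} conditionally on $\mat{Z}$. So it suffices to prove \eqref{eqn:rad}.

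Consider the upper bound. The support function of the intersection of a cube and a
ball is the infimal convolution of their support functions. Together with
\eqref{eqn:khin}, this gives
\[
\max_{\mat{Y}\ \eta\text{-admissible}}\langle\mat{B},\mat{Y}\rangle
=\min_{\mat{B}=\mat{B}'+\mat{B}''}\Big[\sum\nolimits_{jk}|b'_{jk}|+\sqrt\eta\,\frob{\mat{B}''}\Big]
\ge\norm{\langle\mat{B},\eps\rangle}_{L_\eta}.
\]
Taking $\mat{B}=\mat{A}^I\circ\mat{s}\mat{t}^T$ shows that
\begin{equation}\label{eqn:WR}
W(\mat{A}\circ\eps)\le R(\mat{A}).
\end{equation}
Theorem \ref{thm:subg} now gives the upper bounds.

For the lower bound, write $\mat{M}=\mat{A}\circ\eps$, $E=\E\pq{\mat{M}}$, and
$\sigma=\sigma(\mat{A})$. If $\norm{\mat{t}}_p\le1$, Jensen's inequality gives
$E\ge\big\|\big(\E|(\mat{M}\mat{t})_j|\big)_j\big\|_q$. By \eqref{eqn:khin},
$\sigma_1\le\sqrt2E$. The same argument applies to the transpose, so
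$\sigma\le2\sqrt2E$.

Fix $N\ge1$. Put $\eta=\log(\e N)$, $J=\lceil N/\eta\rceil$, and
$\rho=\min_{|I|<N}R_\eta(\mat{A}^I)$. Apply Lemma \ref{lem:local} $J$ times, each time
taking for $I$ the union of the sets $U$ already found. This union has at most
$(J-1)\eta<N$ elements. We obtain $\eta$-admissible matrices $\mat{Y}_1,\dots,\mat{Y}_J$
with disjoint supports and $\pq{\mat{A}\circ\mat{Y}_i}\ge\rho-\sigma$. Define
\[
f_i=\prod\nolimits_{jk}\big(1+\tfrac12(\mat{Y}_i)_{jk}\,\varepsilon_{jk}\big),\qquad
f=\frac1J\sum\nolimits_if_i .
\]
The $f_i$ are positive and independent. They satisfy $\E f_i=1$,
$\E f_i^2\le\e^{\eta/4}$, and $\E[f_i\mat{M}]=\frac12\mat{A}\circ\mat{Y}_i$. In
particular,
\[
\E f^2\le1+\e^{\eta/4}/J\le1+\eta\,\e^{1-3\eta/4}\le7/3 .
\]
Jensen's inequality, Cauchy--Schwarz, and Proposition \ref{prop:signs}(b) yield
\[
\tfrac12(\rho-\sigma)\le\E\big[f\pq{\mat{M}}\big]\le\sqrt{7/3}\cdot\sqrt2\,E .
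\]
Maximize over $N$ to conclude that
$\sigma+R(\mat{A})\le2\sigma+2\sqrt{14/3}\,E\le\big(4\sqrt2+2\sqrt{14/3}\big)E\le10E$.
\end{proof}

\subsection{Tail bound}

For bounded entries, $R_\eta$ also governs the deviations. The argument is standard; see
\cite{DMS93} for the analogous statement about signs. We use Talagrand's convex distance
inequality \cite[Theorem 4.1.1]{Tal95} in the following form. Let $\Omega$ have
probability at least $1/2$ in a product space. Then, for all points $x$ outside a set of
probability $2\e^{-\eta}$, some convex combination of the vectors
$(\mathbf{1}_{x_i\ne x_i'})_i$, with $x'\in\Omega$, has Euclidean norm at most
$2\sqrt\eta$.

\begin{prop}\label{prop:tail}
Let $\mat{Z}$ have independent entries with $|Z_{jk}|\le b_{jk}$, and let
$\mat{B}=(b_{jk})$. For every $\eta\ge1$,
\[
\Prob{\pq{\mat{Z}}>2\,\E\pq{\mat{Z}}+4R_\eta(\mat{B})}\le2\e^{-\eta}.
\]
\end{prop}

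\begin{proof}
Let $\Omega$ be the set of matrices in $\prod_{jk}[-b_{jk},b_{jk}]$ with norm at most
$2\,\E\pq{\mat{Z}}$. It is convex and has probability at least $1/2$. With probability at
least $1-2\e^{-\eta}$, there is therefore a $\mat{Z}'\in\Omega$ with
$|Z_{jk}-Z'_{jk}|\le2b_{jk}y_{jk}$, where $0\le y_{jk}\le1$ and
$\frob{\mat{Y}}\le2\sqrt\eta$. Then $\mat{Z}-\mat{Z}'=4\mat{B}\circ\mat{Y}'$ for some
$\eta$-admissible $\mat{Y}'$.
\end{proof}

\subsection{Optimality}

For fixed exponents, Theorem \ref{thm:main} gives the correct order for every matrix.
The following examples show that none of its terms is redundant.

Let $\mat{A}$ be a single column of $m$ ones. Then
$\pq{\mat{A}\circ\eps}=\sigma_1=m^{1/q}$, whereas $\sigma_2=m^{(1/q-1/2)_+}$ and
$R\le\sqrt{\log(\e(m+1))}\,\sigma_2$. So $\sigma_1$ is needed. A single row shows the
same for $\sigma_2$.

Next let $p\le q$. As in Seginer's example \cite{Seg00}, take $\mat{A}$ block diagonal,
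with $2^{d^2}$ blocks of ones of size $d\times d$. With probability at least $1-1/\e$,
some block receives only positive signs, and then
$\pq{\mat{A}\circ\eps}\ge d^{1/q+1/p'}$. On the other hand,
\[
\sigma(\mat{A})\le d^{1/q+(1/p'-1/2)_+}+d^{1/p'+(1/q-1/2)_+},
\]
which is of smaller order as $d\to\infty$. So $R$ is needed for every pair $p\le q$.

Finally, let $p=2$, let $q\ge2$ be an integer, and let $\mat{A}$ be the $m\times q$
matrix of ones. Here $\gamma=q$. For $\mat{t}=q^{-1/2}(1,\dots,1)^T$, each coordinate of
$(\mat{A}\circ\eps)\mat{t}$ equals $\sqrt q$ with probability $2^{-q}$. By the law of
large numbers,
\[
\liminf_{m\to\infty}m^{-1/q}\,\E\norm{\mat{A}\circ\eps}_{2\to q}\ge\sqrt q/2,
\qquad\text{while}\qquad
m^{-1/q}\big[\sigma(\mat{A})+R(\mat{A})\big]\to1 .
\]
So $\sqrt\gamma$ cannot be replaced by a function of $\gamma$ of smaller order.

\section{Spectral and related error bounds}\label{sec:spectral}

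In this section $1<p\le2\le q<\infty$. If $\norm{\mat{t}}_p\le1$ then
$\sum_kt_k^2\le1$, and the triangle inequality in $\ell_{q/2}$ shows that $\sigma_1$ is
attained at a coordinate vector. The same holds for $\sigma_2$. Thus
\[
\sigma(\mat{A})=\max_k\Big(\sum\nolimits_j|a_{jk}|^q\Big)^{1/q}
+\max_j\Big(\sum\nolimits_k|a_{jk}|^{p'}\Big)^{1/p'}.
\]
We first state the conjectured estimates of \cite{LSw22} (for $p=q=2$) and \cite{LSt25}
as they were posed. Write $\Log d=\max\{1,\log d\}$.

\begin{cor}\label{cor:conj}
For an $n\times n$ matrix $\mat{A}$, let
\[
W'=\max_{1\le d\le n}\ \min_{\substack{J\subset\{1,\dots,n\}\\|J|\le d}}\
\max_{(\mat{s},\mat{t})\in\mathcal{B}}
\Big\|\sum\nolimits_{j,k\notin J}a_{jk}\varepsilon_{jk}s_jt_k\Big\|_{L_{\Log d}} .
\]
Then
\[
\tfrac1{10}\big[\sigma(\mat{A})+W'\big]\le\E\pq{\mat{A}\circ\eps}
\le\C\big[\sqrt\gamma\,\sigma(\mat{A})+W'\big].
\]
\end{cor}

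\begin{proof}
Write $W=W(\mat{A}\circ\eps)$. By Theorem \ref{thm:subg}, \eqref{eqn:rad}, and
\eqref{eqn:WR}, it suffices to show that $W'\le W\le\max\{\sigma(\mat{A}),4W'\}$.

Given $d$, take $N=d$, and let $J$ be the set of indices of the lines in an optimal set
$I$. Deleting more lines only restricts the maximum over $\mathcal{B}$, and
$\Log d\le\log(\e d)$. So $W'\le W$.

Conversely, if $N\le2$ then $\log(\e N)\le2$, and the $L_2$ norms in question are at most
$\sigma(\mat{A})$. If $3\le N\le2n$, put $d=\lfloor(N-1)/2\rfloor$, and let $I$ consist of
the rows and columns indexed by an optimal $J$. Then $|I|<N$ and
$\log(\e N)\le4\Log d$. By \eqref{eqn:khin}, this $N$ contributes at most $4W'$.
\end{proof}

For schemes with bounded errors, Theorem \ref{thm:main} leads to a bound in terms of the
moments and ranges of the individual entries.

\begin{cor}\label{cor:scheme}
Let $\mat{X}$ be an $m\times n$ random matrix with independent entries and mean
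$\mat{A}$. Put $\mat{Z}=\mat{A}-\mat{X}$, and suppose that $|Z_{jk}|\le b_{jk}$. With
$\eta=\log(\e(m+n))$,
\[
\E\pq{\mat{A}-\mat{X}}\le\C\sqrt\gamma\left[
\max_k\Big(\sum\nolimits_j\E|Z_{jk}|^q\Big)^{1/q}
+\max_j\Big(\sum\nolimits_k\E|Z_{jk}|^{p'}\Big)^{1/p'}+R_\eta(\mat{B})\right].
\]
\end{cor}

\begin{proof}
Let $\rho=R_\eta(\mat{B})$, which we may assume is positive. We have
$R(\mat{Z})\le R_\eta(\mat{Z})\le\rho$, so it remains to bound $\E\sigma(\mat{Z})$.

In each column of $\mat{B}$, mark the $\lfloor\eta\rfloor$ largest entries, or all
entries if there are fewer. The marked entries of a column have $\ell_q$ norm at most
$\rho$. Hence each unmarked entry satisfies $b_{jk}^q\le\delta$, where
$\delta=\rho^q/\lfloor\eta\rfloor$. Let $S_k$ be the sum of $|Z_{jk}|^q$ over the unmarked
positions of column $k$. Since $\e^x\le1+2x$ on $[0,1]$, we have
$\E\e^{S_k/\delta}\le\exp(2\,\E S_k/\delta)$. By Jensen's inequality,
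\[
\E\max_kS_k\le\delta\log n+2\max_k\E S_k\le\rho^q+2\max_k\E S_k .
\]
Therefore $\E\sigma_1(\mat{Z})^q\le2\rho^q+2\max_k\sum_j\E|Z_{jk}|^q$. Treat the rows in
the same way, and apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Example application}

Consider the scheme that deletes each entry of $\mat{A}$ with probability one half and
doubles the survivors. Its error is distributed as $\mat{A}\circ\eps$, so
\eqref{eqn:rad} determines its performance on every input.

Take $p=q=2$. Suppose that the bipartite graph of nonzero entries of $\mat{A}$ has no
cycle of length at most $2g$, where $g\ge1$ is an integer. The sizes of the entries are
arbitrary. With $\eta=\log(\e(m+n))$, we claim that
\begin{equation}\label{eqn:girth}
\E\norm{\mat{A}-\mat{X}}_{2\to2}\le\C\,\eta^{1/(2g)}\,\sigma(\mat{A}).
\end{equation}

First, a matrix $\mat{T}$ supported on a tree has norm at most $\sigma(\mat{T})$. To see
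this, root the tree and split the entries according to whether the row or the column is
the parent. One part has disjointly supported rows, and the other has disjointly
supported columns.

Now take $U$ and $\mat{Y}$ from Lemma \ref{lem:local} with $I=\emptyset$, and let
$\mat{S}$ be the symmetric dilation of $\mat{A}\circ\mat{Y}$, indexed by $U$. The diagonal
entry $(\mat{S}^{2g})_{vv}$ involves only the ball of radius $g$ about $v$, and this ball
is a tree. Hence
\[
\norm{\mat{S}}_{2\to2}^{2g}\le\trace\mat{S}^{2g}\le\eta\,\sigma(\mat{A})^{2g}.
\]
It follows that $R(\mat{A})\le(1+\eta^{1/(2g)})\sigma(\mat{A})$, which proves
\eqref{eqn:girth}.

Thus girth of order $\log\log(m+n)$ already makes the error comparable to the largest
Euclidean length of a line. Lata\l a \cite{Lat24} obtained this conclusion, by the same
trace estimate, for matrices with entries in $\{0,1\}$.

\subsection{Comparison with previous results}

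\subsubsection{The spectral norm}
Corollary \ref{cor:conj} with $p=q=2$ is the main estimate of \cite{Lat24} for general
weights, with its factor $\log\log\log n$ removed. In this norm,
$R_\eta(\mat{B})\le\sqrt\eta\max_{jk}b_{jk}$. So Corollary \ref{cor:scheme} contains, up to
a universal constant, the bound of Bandeira and van Handel \cite{BvH16} for bounded
entries, and it can be much smaller. If the scheme above is applied to the $n\times n$
identity, the spectral bound in \cite{GT09} has order $n^{1/4}$ and the bound in
\cite{BvH16} has order $\sqrt{\log n}$. Corollary \ref{cor:scheme} gives the true order,
which is constant.

\subsubsection{Other exponents}
For $p\le q$, comparison with the Gaussian estimates of \cite{LSt25,PT26} can overestimate
the norm of a sign matrix by a factor of order $\sqrt{\log n}$, as the identity shows.
Theorem \ref{thm:main} has no dimensional loss for any distribution and any exponents.

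At $p=\infty$, each expectation on the right of \eqref{eqn:GT} is at most
$\E\norm{\mat{Z}}_{\infty\to q}$. So \eqref{eqn:GT} and Theorem \ref{thm:main} agree there
up to a factor depending on $q$, and we do not improve the numerical constant of
\cite{GT09}. For $q=1$, the quantity $\sigma(\mat{Z})$ is the sum of the Euclidean lengths
of all rows and columns, which is the expression in their $\infty\to1$ bound. Theorem
\ref{thm:main} shows that such square-function terms suffice exactly when $q<p$, and that
$R$ is the only further term needed when $p\le q$.

\end{document}
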